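\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bU}{\bar U}
\newcommand{\bH}{\bar H}
\newcommand{\bP}{\bar\Phi}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Singularities from small amplitude water waves]{Singularity formation for small amplitude gravity water waves in finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study three dimensional irrotational gravity water waves above a flat bottom, and prove that singularities can arise from perturbations of still water of arbitrarily small amplitude. The initial data are smooth and compactly supported, and are as small as one wishes in $W^{N,\infty}$ and in $\dot H^1\cap\dot H^N$. The breakdown is stable under perturbations, and it occurs even if the surface is allowed to overturn. The proof combines a focusing construction for the shallow water equations with a monotonicity formula for the velocity potential.
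\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We are concerned with the lifespan of three dimensional gravity water waves over a flat bottom. The fluid is inviscid, incompressible and irrotational, and there is no surface tension. At time $t$ it fills a region $\Omega(t)\subset\R^2\times(0,\infty)$, with coordinates $(x,y)$. This region lies between the bottom $\{y=0\}$ and a free surface $\Gamma(t)$, whose height tends to $h>0$ at infinity. The velocity potential $\phi$ and the pressure $p$ solve
\begin{equation}\label{ww}
\Delta\phi=0,\qquad \phi_t+\tfrac12|\nabla\phi|^2+gy+p=0\qquad\text{in }\Omega(t),
\end{equation}
with the boundary conditions
\begin{equation}\label{bc}
\phi_y=0\ \text{ on }\{y=0\},\qquad p=0\ \text{ on }\Gamma(t),\qquad \Gamma(t)\text{ is transported by }\nabla\phi .
\end{equation}
The conserved energy is
\[
\cE=\frac12\int_{\Omega(t)}|\nabla\phi|^2+g\int_{\Omega(t)\triangle\{0<y<h\}}|y-h| .
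\]
The initial data consist of a surface $y=h+\eta_0(x)$ and of the trace $\psi_0(x)$ of $\phi$ on it.

Local well-posedness in Sobolev spaces is by now well understood, see Wu \cite{Wu99}, Lannes \cite{La} and Alazard-Burq-Zuily \cite{ABZ}. For the two dimensional problem in finite depth, Harrop-Griffiths, Ifrim and Tataru \cite{HIT} proved that Sobolev data of size $\epsilon$ survive for a time $\epsilon^{-2}$. Their energy estimates and their continuation criterion are governed by pointwise control norms of the slope and of the velocity. In three dimensions, small, smooth and localized data lead to global solutions. This is due to Germain-Masmoudi-Shatah \cite{GMS} and Wu \cite{Wu11} in deep water, and to Wang \cite{Wang} above a flat bottom. In deep water, Ifrim-Pineau-Tataru \cite{IPT} have recently removed the localization assumption. Long waves of large amplitude exist on the time scale of the shallow water equations, by Alvarez-Samaniego and Lannes \cite{ASL} and Iguchi \cite{Ig}.

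The known singularities start far from still water. Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{turn} showed that a steep graph can overturn, with the solution remaining smooth. The splash singularities of Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{splash} and of Coutand-Shkoller \cite{CS} are obtained from surfaces which nearly touch themselves; for the problem of reaching them from a graph see \cite{struct}. Other scenarios include angled crests \cite{CEG}, collapsing cavities \cite{LuoYang}, and a short breakdown argument of Zhou \cite{Zhou} for a fluid in a container.

This leaves open whether a smooth wave can become singular if initially its height, slope and velocity are everywhere small. We show that it can. Since overturning is not a singularity of the flow, we work with a class of solutions in which it is permitted.

\begin{definition}\label{d:class}
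A solution of \eqref{ww}, \eqref{bc} on $[t_0,t_1]$ is \emph{classical} if the following hold.
\begin{itemize}
\item[(i)] $\Omega(t)$ is connected and has bounded height. Its boundary is the disjoint union of the bottom and of an embedded $C^2$ surface $\Gamma(t)$.
\item[(ii)] $\phi$ is $C^3$ in $(x,y,t)$ up to the boundary, and $\nabla\phi$, $\nabla^2\phi$ are bounded.
\item[(iii)] As $|x|\to\infty$, uniformly in $t$, we have $\phi+gh(t-t_0)\to0$ and $p+gy\to gh$ in $\Omega(t)$, and $y\to h$ on $\Gamma(t)$.
\item[(iv)] The energy is finite and constant.
\end{itemize}
\end{definition}

The solutions which the local theory provides for smooth Sobolev data are classical. Our main result is as follows.

\begin{theorem}\label{t:main}
Let $g,h,\delta>0$ and $N\ge1$. Then there exist radial functions $\eta_0,\psi_0\in C_c^\infty(\R^2)$ with
\begin{equation}\label{small}
\|(\eta_0,\nabla\psi_0)\|_{W^{N,\infty}}+\|\nabla(\eta_0,\nabla\psi_0)\|_{H^N}\le\delta,
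\end{equation}
and a time $T_*<\infty$, such that there is no classical solution on $[0,T_*]$ with these data. The same is true for all data, radial or not, in a neighborhood of $(\eta_0,\psi_0)$ in $H^4\times H^4$.
\end{theorem}

Thus in finite time the solution either loses its smoothness, or its surface runs into itself or into the bottom. To our knowledge this is the first singularity for three dimensional water waves which starts from data of small amplitude.

Three limitations should be kept in mind. First, the energy of our data is large, so there is no conflict with \cite{Wang}. The theorem says that the low frequency hypotheses in such results cannot be replaced by pointwise smallness. Second, the argument is by contradiction, and does not identify the type of the singularity. Third, we use focusing in two horizontal directions. The global small data problem in the two dimensional setting of \cite{HIT} is not settled here.

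The proof has two parts. The first is about the shallow water equations
\begin{equation}\label{sw}
H_t+\dv(HU)=0,\qquad U_t+U\cdot\nabla U+\nabla H=0,\qquad x\in\R^2 .
\end{equation}
We construct a converging ring wave of arbitrarily small initial amplitude. It stays smooth while it grows into a steep front whose height is a prescribed large multiple of the depth. Converging compressible flows have a long history, see \cite{JT,MRRS} and the references there. Our difficulty is that a small wave has to travel very far without forming a shock. We solve the equations sideways, using the mass coordinate as time. This exchange of variables is borrowed from control theory \cite{LR}. In the new direction the linearized equations preserve positivity, and the symmetries of \eqref{sw} yield the one sided gradient bounds that we need.

The second part shows that a classical water wave cannot pass through this stage. The front releases a tongue of water over the still layer, and the potential increases along the particles in the tongue. On the bottom, however, the potential can only decrease. The link between these two facts is a monotonicity formula in a freely falling frame. If $V=g(t_*-t)$ and $\Psi=\phi-Vy-V^3/6g$, then
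\[
t\mapsto\int_{\Omega(t)\cap\{\Psi>\lambda\}}|\nabla\Psi|^2
\]
is nondecreasing for as long as $\lambda$ exceeds the supremum of $\Psi$ on the bottom. It follows that in most of the fluid the potential cannot be much larger than on the bottom nearby, whatever the shape of the surface.

To follow the tongue we use the relative energy method of Dafermos \cite{Daf} and DiPerna \cite{DiP}, with a reference flow modeled on Ritter's dam break solution \cite{Ri}. By itself, the method allows the relative energy to grow like $t^{4/3}$, while the energy of the tongue is of size $t$. An inequality for the action of the particles reduces the exponent to $2/3$, and this closes the argument. No bounds on the solution are used other than its energy.

The focusing flow is constructed in Section~\ref{s:sw}. Section~\ref{s:long} introduces the long wave scaling and the basic estimates for the pressure. The monotonicity formula is proved in Section~\ref{s:mono}, the relative energy estimate in Section~\ref{s:rel}, and the action inequality in Section~\ref{s:act}. These are combined in Section~\ref{s:proof}.

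\section{A focusing shallow water flow}\label{s:sw}

We describe radial solutions of \eqref{sw} in the reversed time $\tau=-t$, writing $r=|x|$, $H=c^2$ and $U=-q\,e_r$. The Riemann invariants $w=2c+q$ and $z=2c-q$ solve
\begin{equation}\label{riem}
\partial_+w=\partial_-z=-\frac{qc}{r},\qquad \partial_\pm=\partial_\tau+(q\pm c)\partial_r .
\end{equation}
We use the standard theory of diagonal quasilinear hyperbolic systems in one space dimension, see \cite{LY}. Smooth compatible data give a unique smooth solution, with finite speed of propagation, on a time interval which depends only on their $C^1$ norm. The solution continues as long as it remains bounded in $C^1$, in a region where the coefficients are smooth.

\begin{proposition}\label{p:sw}
Let $0<\sigma<\frac1{10}$, $h=\sigma^2$ and $\delta>0$. Then there exist $t_0<0$ and a smooth radial solution $(\bU,\bH)$ of \eqref{sw} on $\R^2\times[t_0,0]$, with $\bH>0$ and $(\bU,\bH-h)$ compactly supported, which has the following properties.
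\begin{itemize}
\item[(a)] $\|(\bU,\bH-h)(t_0)\|_{L^\infty\cap\dot H^1}\le\delta$.
\item[(b)] $(\bU,\bH)=(0,h)$ for $|x|\le1$, at all times.
\item[(c)] At $t=0$ we have $0<w,z\le4$ and $|z_r|\le8$ for all $r$. Moreover $w=4$ for $1+\sigma\le r\le2$, and $|w_r|\le4$ for $r\ge2$.
\end{itemize}
\end{proposition}

In particular, at $t=0$ the depth rises from $\sigma^2$ at $r=1$ to at least $1$ at $r=1+\sigma$.

\begin{proof}
{\em 1. The sideways problem.} Let $\kappa>0$ be a small constant, to be chosen in terms of $\sigma$. We take a smooth function $w_0(r)$ which equals $2\sigma$ for $r\le1$, is nondecreasing on $[1,2]$, and equals $4$ on $[1+\sigma,2]$. For $r\ge2$ we require
\[
-\kappa(w_0-2\sigma)\le rw_0'\le0,
\]
with equality on the left for $r\ge3$.

In terms of the mass coordinate $m=\int_1^rr'c^2\,dr'$ and of $\tau$, the system \eqref{riem} reads
\begin{equation}\label{side}
w_m+\frac{w_\tau}{rc^3}=-\frac{q}{r^2c^2},\qquad
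z_m-\frac{z_\tau}{rc^3}=\frac{q}{r^2c^2},\qquad r_m=\frac1{rc^2}.
\end{equation}
We regard $m\ge0$ as time and $\tau\ge0$ as space. Only $w$ is incoming at $\tau=0$, and we prescribe
\[
(w,z,r)=(2\sigma,2\sigma,1)\ \text{ at }m=0,\qquad w=w_0(r)\ \text{ at }\tau=0 .
\]
These data are compatible to all orders, so iteration along characteristics gives a smooth local solution. From \eqref{side} we get $\partial_m(rr_\tau-rq)=0$. Hence $r_\tau=q$, and passing to the coordinates $(r,\tau)$ we obtain a solution of \eqref{riem}. By finite speed of propagation,
\begin{equation}\label{front}
w=z=2\sigma\qquad\text{for }r\le1+\sigma\tau .
\end{equation}
In particular, for bounded $m$ the solution is nontrivial only for bounded $\tau$.

From now on derivatives are taken in the coordinates $(r,\tau)$. We have $\partial_+m=-\partial_-m=rc^3$. Set
\[
A=-w_\tau,\qquad B=-z_\tau,\qquad P=rw_r,\qquad Q=rz_r,
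\]
so that
\begin{equation}\label{AB}
rA=(q+c)P+qc,\qquad rB=(q-c)Q+qc .
\end{equation}
The linearization of \eqref{riem} is
\begin{equation}\label{lin}
\begin{aligned}
r\partial_+f_1&=-\tfrac14(3P+w)f_1+\tfrac14(P+z)f_2,\\
-r\partial_-f_2&=\tfrac14(Q+w)f_1-\tfrac14(3Q+z)f_2 .
\end{aligned}
\end{equation}
By translation and scaling invariance, both $(A,B)$ and $(P-\tau A,Q-\tau B)$ solve \eqref{lin}.

We argue by continuity in $m$. On $0\le m\le m_0$ we assume that
\begin{equation}\label{boot}
\begin{gathered}
\sigma<w,z<5,\qquad q+c>0,\qquad P+z>0,\qquad Q+w>0,\\
w-2\sigma<2C_0q\qquad\text{when }\tau=0,\ r\ge2 .
\end{gathered}
\end{equation}
The constant $C_0=C_0(\sigma)$ is fixed in Step 4, and $\kappa$ is chosen after it. Both equations in \eqref{lin} are integrated toward increasing $m$, and by \eqref{boot} their off-diagonal coefficients are positive. Removing the diagonal terms with integrating factors, we obtain a Volterra system with nonnegative kernels. Therefore a supersolution of \eqref{lin} which vanishes at $m=0$, and has $f_1\ge0$ at $\tau=0$, is nonnegative.

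\medskip
{\em 2. Signs.} Conservation of mass gives
\begin{equation}\label{flux}
rc^2q=\frac12\int_1^rr'c\,(A+B)\,dr' .
\end{equation}
On $\tau=0$, $r\ge2$ we have $q>0$ and $-P\le2\kappa C_0q$. For small $\kappa$ this implies
\begin{equation}\label{Abd}
rA\ge\tfrac12qc\qquad\text{when }\tau=0,\ r\ge2 .
\end{equation}
On $\tau=0$, $r\le2$ we have $P\ge0$. There \eqref{AB} and \eqref{flux} express $A$ as a nonnegative source plus a Volterra integral of $A+B$ with a nonnegative kernel. The same positivity argument therefore gives $A,B\ge0$ everywhere. Then $q\ge0$ by \eqref{flux}, and integrating \eqref{riem} we find
\begin{equation}\label{range}
2\sigma\le z\le w\le4 .
\end{equation}
It follows that $\sigma\le c\le2$, $\ 0\le q\le 2c$, $\ qc\le2$, $\ |q-c|\le2$, and
\[
\tfrac12\sigma r\le\sqrt{1+m}\le2r .
\]

\medskip
{\em 3. Gradient bounds.} Let $\mu=\frac{\sigma}{32}\sqrt{1+m}$. Since $A,B\ge0$ and $\mu$ increases with $m$, the pair
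\[
(P-\tau A+\mu A,\ Q-\tau B+\mu B)
\]
is a supersolution of \eqref{lin}, and it vanishes at $m=0$. Its first component is nonnegative at $\tau=0$. This is clear for $r\le 2$, while for $r\ge2$ it follows from \eqref{Abd} if $\kappa$ is small. We conclude that $P\ge-\mu A$ and $Q\ge-\mu B$. By \eqref{AB} and $\mu/r\le\sigma/16$, this gives
\begin{equation}\label{lower}
P,\ Q\ \ge\ -\frac\sigma8\,qc\ \ge\ -\frac\sigma4 .
\end{equation}

For the upper bounds we use Riccati equations, as in Lax \cite{Lax}. Differentiating \eqref{riem}, we have
\begin{align*}
r\partial_+P&=-\tfrac34P^2+\tfrac14PQ+\tfrac14(2w-z)P+\tfrac14zQ+qc,\\
-r\partial_-Q&=-\tfrac34Q^2+\tfrac14PQ+\tfrac14(2z-w)Q+\tfrac14wP-qc,
\end{align*}
and also
\begin{equation}\label{dminus}
-r\partial_-c=\tfrac12c(q+P),\qquad -r\partial_-q=cP .
\end{equation}
At a point where $Q=4c$ these give
\[
-r\partial_-(Q-4c)=-10c^2-6qc-\tfrac14zP<0,
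\]
since $-zP\le z^2\le4c^2$. Hence $Q<4c\le8$ everywhere. The equation for $P$ then shows that $P\le C(\sigma)$.

\medskip
{\em 4. The velocity controls the amplitude.} Fix a point $(r,\tau)$ with $r>1+\sigma\tau$. Follow the $\partial_-$ characteristic $r(\tau')$, $\tau'\ge\tau$, until it enters the region \eqref{front}. Along the way $r(\tau')\ge\sigma\tau'$ and $r(\tau')\ge r-2(\tau'-\tau)$, so $r(\tau')\ge\sigma r/3$. Thus $\partial_-m\le-\sigma^4r/3$. As $m\le2r^2$ at the starting point, the trip lasts at most $6r/\sigma^4$, and
\[
\int\frac{d\tau'}{r(\tau')}\le18\sigma^{-5}.
\]
By \eqref{lower} and \eqref{dminus} we have $\partial_-q\le q/r(\tau')$. Hence $q\le C(\sigma)q(r,\tau)$ on the characteristic. Integrating the equation for $z$ yields $z-2\sigma\le C(\sigma)q$ at $(r,\tau)$, and therefore
\begin{equation}\label{qamp}
w-2\sigma\le C_0q,
\end{equation}
with $C_0$ depending only on $\sigma$.

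The bounds \eqref{range}, \eqref{lower} and \eqref{qamp} improve \eqref{boot}, and we also control the $C^1$ norm. So the solution exists for all $r\ge1$, $\tau\ge0$. We extend it by the still state for $r<1$.

\medskip
{\em 5. Decay and truncation.} Along the $\partial_+$ characteristics we have
\[
r\frac{dw}{dr}=-\frac{qc}{q+c}\le-\frac q3\le-\kappa(w-2\sigma),
\]
provided that $\kappa\le1/(3C_0)$. In view of the choice of $w_0$, this gives
\[
0\le z-2\sigma\le w-2\sigma\le12\,r^{-\kappa}.
\]
These functions are supported in $r\ge\sigma\tau$, so they tend to zero uniformly as $\tau\to\infty$. Next, the integrals of $w_r$ and $z_r$ in $r$ vanish. By \eqref{lower} and the boundedness of $P$ and $Q$, it follows that
\[
\int(P^2+Q^2+q^2)\frac{dr}r\le C(\sigma)\int_{\sigma\tau}^\infty q\,\frac{dr}r\longrightarrow0 .
\]
Hence (a) holds, with room to spare, at $t_0=-\tau_0$ for some large $\tau_0$.

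It remains to make the support compact. At $\tau=\tau_0$ we multiply $w-2\sigma$ and $z-2\sigma$ by a cutoff which equals $1$ for $r\le R$ and $0$ for $r\ge2R$. This preserves (a) if $R$ is large. In the variables $(r/R,\tau/R)$, the new data are bounded in $C^1$ on $r\ge R/4$, uniformly in $R$, and must be evolved only for a time $\tau_0/R$. So for large $R$ the new solution exists on $r\ge R/3$, $0\le\tau\le\tau_0$. There it is close to the still state and has derivatives $O(1/R)$. It agrees with the old solution near $r=R/2$, and is the still state for $r\ge3R$. Gluing the two solutions proves the proposition.
\end{proof}

Being radial, $\bU$ has a potential. We normalize it so that $\bP(t_0)$ has compact support and
\begin{equation}\label{Phi}
\nabla\bP=\bU,\qquad\bP_t+\tfrac12|\bU|^2+\bH=0 .
\end{equation}

\section{The long wave scaling}\label{s:long}

\subsection{The setting}
We take $g=1$ and $h=\sigma^2$, and fix a flow as in Proposition~\ref{p:sw}. Given $\eps>0$, we use $\eps x$, $\eps t$ and $\eps\phi$ as the new $x$, $t$ and $\phi$, leaving $y$ and $p$ unchanged. With
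\[
\nabla^\eps=(\nabla_x,\eps^{-1}\partial_y),\qquad\bu=(u,v)=\nabla^\eps\phi,\qquad D_t=\partial_t+\bu\cdot\nabla^\eps,
\]
the equations become
\begin{equation}\label{euler}
\nabla^\eps\cdot\bu=0,\qquad D_tu=-\nabla_xp,\qquad\eps D_tv=-p_y-1,\qquad D_t\phi=\tfrac12|\bu|^2-y-p .
\end{equation}
The particle flow preserves volume. On the bottom, the traces $\phi_b$ and $p_b$ satisfy
\begin{equation}\label{hj}
\partial_t\phi_b+\tfrac12|\nabla\phi_b|^2+p_b=0 .
\end{equation}

For the rest of the paper we consider a \emph{sequence} of classical solutions on a fixed interval $[t_0,t_1]$, with $t_1>0$ and $\eps\to0$. Their data at $t_0$ are a surface $y=\eta(x)$ and a trace $\psi(x)$ such that
\begin{equation}\label{data}
\|\eta-\bH(t_0)\|_{H^4}+\|\psi-\bP(t_0)\|_{H^4}\to0 .
\end{equation}
We suppress the index, and write $o(1)$ for quantities which tend to zero along the sequence. Constants never depend on the index. They may depend on the flow $(\bU,\bH)$ and on test functions, unless they are called \emph{absolute}.

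At $t=t_0$ the function $\phi-\psi$ vanishes on the surface, satisfies the Neumann condition on the bottom, and solves $\nabla^\eps\cdot\nabla^\eps(\phi-\psi)=-\Delta\psi$. The maximum principle, with barriers $C\eps^2(C-y^2)$, gives $|\phi-\psi|\lesssim\eps^2$. The energy identity and Poincar\'e's inequality in $y$ give $\|\nabla^\eps(\phi-\psi)\|_{L^2}\lesssim\eps$. Hence
\begin{equation}\label{init}
\|\phi-\bP\|_{L^\infty(\Omega(t_0))}+\|\bu-(\bU,0)\|_{L^2(\Omega(t_0))}=o(1).
\end{equation}

For a function $f$ on $\Omega(t)$, let $[f](x,t)$ be its integral in $y$ over the vertical section of $\Omega(t)$, which need not be an interval. Let $\rho=[1]$. For $H\ge0$ we define
\[
\cV_H=[y]-H\rho+\tfrac12H^2=\int_0^\infty(y-H)(\one_\Omega-\one_{y<H})\,dy .
\]
The last integrand is nonnegative. Since $[y]\ge\rho^2/2$, we also have $\cV_H\ge\frac12(\rho-H)^2$. The rescaled energy $\cE=\frac12\int_\Omega|\bu|^2+\int\cV_h\,dx$ is bounded along the sequence. So for bounded sets $\mathcal B\subset\R^2$ and for $\Lambda\ge1$ we have
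\begin{equation}\label{apriori}
\|\bu\|_{L^2}+\|\rho-h\|_{L^2}+\int_{\mathcal B}[1+y]\,dx\lesssim1,\qquad|\Omega\cap\{y>\Lambda\}|\lesssim\Lambda^{-1}.
\end{equation}

Thin jets may rise very high, so we truncate at the height $Y=\eps^{-3/4}$. Set
\[
K=\tfrac12[\one_{y<Y}v^2],\qquad W_H=[\min(y,Y)]-H\rho+\tfrac12H^2 .
\]
If $H\le Y$, then the integral formula above, with $\min(y,Y)$ in place of $y$, shows that $0\le W_H\le\cV_H$. We also fix a smooth function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{The pressure}
The first lemma is the usual argument behind the Taylor sign condition, see \cite{Wu99,La}.

\begin{lemma}\label{l:pos}
We have $p\ge0$. In particular, $\phi_b$ is nonincreasing in time.
\end{lemma}

\begin{proof}
In the original variables $\Delta p=-|\nabla^2\phi|^2\le0$. Also $p=0$ on $\Gamma$, and $\liminf p\ge0$ at infinity. A negative minimum cannot be attained in the interior, nor on the bottom, where $p_y<0$. The second assertion follows from \eqref{hj}.
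\end{proof}

The next lemma is a localized form of classical balance laws, compare \cite{BO}.

\begin{lemma}\label{l:vert}
Let $\chi(x,t)$ be Lipschitz and compactly supported. Integrating over $\R^2$ and over any subinterval of $[t_0,t_1]$, we have
\begin{align}
\iint\chi\,p_b&=\iint\chi\rho+o(1),\label{v1}\\
\iint\chi\,[\one_{y<Y}p]&=\iint\chi\,\big([\min(y,Y)]-2K\big)+o(1).\label{v2}
\end{align}
If $\chi=\chi(x)$, $0\le\chi\le1$ and $|\nabla\chi|\le1$, then with an absolute constant $C$,
\begin{equation}\label{v3}
\iint\chi\,[\one_{Y<y<2/\eps}\,p]\le C\int\!\!\int_{\Omega\cap\{y>Y\}}(y+|\bu|^2)+o(1).
\end{equation}
The errors are uniform for $\chi$ in a bounded set of Lipschitz functions with a common compact support.
\end{lemma}

\begin{proof}
For a bounded Lipschitz function $a(y)$, the equations \eqref{euler} give
\[
\eps\frac d{dt}\int_\Omega\chi av=\eps\int_\Omega(\chi_t+u\cdot\nabla\chi)av+\int_\Omega\chi\big(a'(v^2+p)-a\big)+a(0)\int\chi p_b\,dx .
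\]
Choose $a=1$ for \eqref{v1} and $a=\min(y,Y)$ for \eqref{v2}. By \eqref{apriori}, the terms with a factor $\eps$ are $O(\eps Y)$. For \eqref{v3} choose $a=(\min(y,2/\eps)-Y)_+$. Then $\eps a\le2$, and $a$ vanishes outside a set of volume $O(1/Y)$, so the terms at the endpoints of the time interval are $o(1)$.
\end{proof}

\section{The monotonicity formula}\label{s:mono}

Here we compare the potential in the fluid with the potential on the bottom. For a graph this could be done by integrating along vertical segments. In general, part of the fluid may be almost cut off from the bottom by a thin film of air. The following identity expresses the fact that such a part must fall.

\begin{lemma}\label{l:mono}
Let $b(x,y)$ be smooth, let $V=(t_*-t)/\eps$, and set
\[
\Psi=\phi+b-\eps Vy-\tfrac16\eps V^3,\qquad\bw=\bu-Ve_y .
\]
Let $f$ be a smooth function such that $f(\Psi)$ vanishes on the bottom and for large $x$. Then
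\[
\frac d{dt}\int_\Omega f(\Psi)|\bw|^2=\int_\Omega f'(\Psi)\Big(\tfrac12|\bw|^4+p|\bw|^2+\big(|\bw|^2\bu+2p\bw\big)\cdot\nabla^\eps b\Big).
\]
\end{lemma}

\begin{proof}
From \eqref{euler} we compute
\[
\nabla^\eps\Psi=\bw+\nabla^\eps b,\qquad D_t\Psi=\tfrac12|\bw|^2-p+\bu\cdot\nabla^\eps b,\qquad D_t\bw=-\nabla^\eps p .
\]
Since $\bw$ is divergence free, $p=0$ on $\Gamma$ and $f(\Psi)=0$ on the bottom, we have
\[
-2\int_\Omega f(\Psi)\,\bw\cdot\nabla^\eps p=2\int_\Omega p\,f'(\Psi)\,\bw\cdot(\bw+\nabla^\eps b).
\]
Adding the term $\int_\Omega f'(\Psi)|\bw|^2D_t\Psi$ gives the result.
\end{proof}

For $b=0$ and $f'\ge0$ the right hand side is nonnegative, which gives the formula in the introduction. The function $b$ serves to localize it.

\begin{proposition}\label{p:ceil}
Let $t_0\le t<t_1$ and $\ell,\Lambda>0$, and let $\mathcal B\subset\R^2$ be bounded. Outside a set of volume $o(1)$, the points $(x,y)\in\Omega(t)$ with $x\in\mathcal B$ satisfy
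\begin{equation}\label{ceil}
\phi(x,y,t)\le\ell+\max\Big\{-\Lambda,\ \sup_{|\bar x-x|\le3\ell}\phi_b(\bar x,t)\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\mathcal B$ is a disc of radius $\ell$, with center $x_0$. By \eqref{init} and Lemma~\ref{l:pos} we have $\phi_b\le M_0:=1+\sup|\bP(t_0)|$ at all times. Let
\[
M_1=\max\Big\{-\Lambda,\sup_{|\bar x-x_0|\le2\ell}\phi_b(\bar x,t)\Big\},\qquad
b=(M_0-M_1)\,\chi_0\Big(\frac{|x-x_0|}\ell\Big)\chi_0(\eps y).
\]
Then $\nabla^\eps b$ is bounded, and $\phi+b\le M_0$ on the bottom from time $t$ on.

We apply Lemma~\ref{l:mono} on $[t,t_*]$, with $t_*=t+\eps^{3/4}$. On this interval $V$ decreases from $\eps^{-1/4}$ to $0$. We take $f$ nondecreasing, equal to $0$ below $M_0+\ell/4$ and to $1$ above $M_0+\ell/2$. The hypotheses of the lemma hold, at infinity because of Definition~\ref{d:class}(iii). Since $p\ge0$ and $|\bu|\le|\bw|+V$, Young's inequality gives
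\[
\frac d{dt}\int_\Omega f(\Psi)|\bw|^2\ge-C\int_{\Omega\cap\supp b}(1+V^2+p).
\]
The time integral of the right hand side is bounded, by \eqref{apriori}, \eqref{v2} and \eqref{v3}. At time $t_*$ we have $\bw=\bu$. Hence at time $t$,
\[
\int_{\Omega(t)}f(\Psi)\,|\bu-\eps^{-1/4}e_y|^2\lesssim1 .
\]
As $\bu$ is bounded in $L^2$, the set where $\Psi\ge M_0+\ell/2$ has volume $O(\eps^{1/2})$. For small $\eps$, this set contains all points with $x\in\mathcal B$, $y\le\eps^{-1/2}$ and $\phi>M_1+\ell$. The points with $y>\eps^{-1/2}$ also have volume $O(\eps^{1/2})$.
\end{proof}

We complement this with a bound for $\phi_b$. Let $j\ge0$ be a smooth even function on $\R^2$ with integral one, supported in $|x|\le\ell/2$, and let $k=j*j$.

\begin{lemma}\label{l:path}
Let $\gamma:[t_0,t]\to\R^2$ be a Lipschitz path, with $t>t_0+\ell$, and let $|\bar x-\gamma(t)|\le3\ell$. Then, uniformly in $\gamma$ and $\bar x$, and with $C$ independent of $\ell$,
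\[
\phi_b(\bar x,t)\le\bP(\gamma(t_0),t_0)+\int_{t_0}^t\tfrac12|\dot\gamma|^2\,ds-\int_{t_0}^{t-\ell}(k*p_b)(\gamma(s),s)\,ds+4\int_{t-\ell}^t|\dot\gamma|\,ds+C\ell+o(1).
\]
\end{lemma}

\begin{proof}
By \eqref{hj}, along any path $\tilde\gamma$ the derivative of $\phi_b$ is at most $\frac12|\dot{\tilde\gamma}|^2-p_b$. Take $\tilde\gamma=\gamma+\xi$ on $[t_0,t-\ell]$, where $|\xi|\le\ell$. On $[t-\ell,t]$ let the shift move linearly from $\xi$ to $\bar x-\gamma(t)$, with speed at most $4$, and discard $p_b$. Now average in $\xi$ against $k$, and use \eqref{init}.
\end{proof}

\section{The relative energy}\label{s:rel}

Let $(U,H)$ be smooth, with $H\ge0$ and $(U,H-h)$ compactly supported in $x$. We define the relative energy and the residuals by
\begin{gather*}
E(t)=\frac12\int_\Omega\big(|u-U|^2+v^2\big)+\int\cV_H\,dx,\\
R_1=U_t+U\cdot\nabla U+\nabla H,\qquad R_2=H_t+\dv(HU).
\end{gather*}
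The function $E$ is bounded along the sequence, uniformly in $t$. It controls $\frac12\|\rho-H\|_{L^2}^2$ and $\int(K+W_H)\,dx$.

\begin{proposition}\label{p:rel}
Suppose that on $[t',t]$ we have $|U|\le M$, $\nabla U+\nabla U^T\ge-2M$ and $\dv U\le M+\nu$, where $M\ge1$ is a constant and $\nu(x,s)\ge0$ is bounded. Then, with an absolute constant $C$,
\[
E(t)\le E(t')+\int_{t'}^t\Big(CME+2\int\nu K\,dx+\int_\Omega|u-U||R_1|+\int|R_2||\rho-H|\,dx\Big)ds+o(1).
\]
\end{proposition}

\begin{proof}
Write $\chi_0$ for $\chi_0(\eps y)$. By \eqref{apriori}, $E$ differs by $o(1)$ from
\[
\tilde E=\cE+\int_\Omega\chi_0\big(\tfrac12|U|^2-U\cdot u-H+h\big)+\frac12\int(H^2-h^2)\,dx .
\]
The energy $\cE$ is constant, and the other two integrands have compact support. We have
\begin{align*}
D_t\big(\tfrac12|U|^2-U\cdot u-H\big)={}&-(u-U)\cdot\big((u-U)\cdot\nabla U+R_1\big)\\
&+U\cdot\nabla_xp+H\dv U-R_2,
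\end{align*}
as well as $\int HH_t=\int(HR_2-\frac12H^2\dv U)$. Integrating the pressure term by parts, we obtain
\begin{align*}
\tilde E'={}&-\int_\Omega\chi_0\,(u-U)\cdot\big((u-U)\cdot\nabla U+R_1\big)-\int R_2(\rho-H)\,dx\\
&-\int\dv U\,\big([\chi_0p]-H\rho+\tfrac12H^2\big)\,dx-\int_\Omega\chi_0'\,v\,U\cdot u+o(1).
\end{align*}
The first line is bounded as claimed. The set $\Omega\cap\{y>Y\}$ has volume $o(1)$, so
\begin{equation}\label{high}
\int_{\Omega\cap\{y>Y\}}(y+|\bu|^2)\le CE+o(1),
\end{equation}
with $C$ absolute. This bounds the term containing $\chi_0'$.

We split the pressure at the height $Y$. For the upper part we use $p\ge0$ and $-\dv U\le2M$, followed by \eqref{v3} with $\chi=1$ on the support of $U$, and then \eqref{high}. For the lower part we use \eqref{v2} with $\chi=\dv U$. Up to $o(1)$, the remaining contribution is
\[
\iint\dv U\,(2K-W_H)\le\iint\big(2(M+\nu)K+2MW_H\big). \qedhere
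\]
\end{proof}

For the flow $(\bU,\bH)$ the residuals vanish, and $E(t_0)=o(1)$ by \eqref{data} and \eqref{init}. We apply Proposition~\ref{p:rel} with $M$ large and $\nu=0$. Gronwall's inequality for $\limsup E$ then gives
\begin{equation}\label{stage1}
E(t)=o(1)\qquad\text{for }t_0\le t\le0,\quad(U,H)=(\bU,\bH).
\end{equation}

\section{The action inequality}\label{s:act}

After $t=0$ our reference flow will contain a rarefaction wave, with $\nu\approx2/(3t)$. Bounding $\int K$ by $E$ in Proposition~\ref{p:rel} would allow growth like $t^{4/3}$. In this section we show that on average $\int K$ is at most $E/2$. The same argument limits the speed at which water can invade the still layer.

Let $0<T<\min\{t_1,\frac14\}$. We take $(U,H)=(\bU,\bH)$ on $[t_0,0]$. On $(0,T]$ we allow any smooth pair as in Section~\ref{s:rel} with $H\le5$; it may jump at $t=0$. We write $W=W_H$.

\begin{proposition}\label{p:act}
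For $0<t\le T$ we have
\begin{equation}\label{equi}
\limsup\int_0^t\Big(2\int_{|x|<2}K\,dx-E\Big)ds\le0,
\end{equation}
and, with an absolute constant $C$,
\begin{equation}\label{speed}
\limsup\int_{|x|<1-7t/2}\rho(x,t)\,dx\le C\Big(h+\limsup\frac1t\int_0^tE\,ds\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\zeta\in C_c^\infty(\R^2)$, with $0\le\zeta\le1$ and $\zeta=1$ for $|x|\le2$. Using a logarithmic cutoff, we can make
\[
\vartheta=\|\nabla\zeta\|_{L^2}+\|\nabla\zeta\|_{L^4}
\]
arbitrarily small. Let $\ell$, $j$ and $k$ be as in Lemma~\ref{l:path}. We will pass to the limit first along the sequence, then as $\ell\to0$, and finally as $\vartheta\to0$. The symbol $\mathbf{err}$ stands for any quantity bounded in absolute value by $C\vartheta+C_\zeta\ell+o(1)$, where $C_\zeta$ is independent of $\ell$, and $C$ is independent of both $\ell$ and $\zeta$.

\medskip
{\em 1. The good particles.} For a particle $\alpha\in\Omega(t_0)$ with trajectory $(x(s),y(s))$, define
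\[
I(\alpha)=\int_{t_0}^t(p+y)\,ds,\qquad J(\alpha)=\int_{t_0}^{t-\ell}(k*p_b)(x(s),s)\,ds .
\]
Consider the particles with $x(s)\in\supp\zeta$ for all $s\in[t_0,t]$. Their total volume is bounded. By \eqref{v1}, we can choose $\Lambda$, depending on $\zeta$ and $\ell$, so that $J+\sup|\bP|\le\Lambda$ for all of them.

Let $G$ be the set of such particles which stay below the height $Y$, and satisfy \eqref{ceil} at time $t$. We claim that these two conditions remove a volume $o(1)$. For the second one this is Proposition~\ref{p:ceil}. For the first, note that $|D_ty^{3/2}|\le\eps^{-1}(y+v^2)$ and that the initial heights are bounded. By \eqref{apriori}, the particles in question which reach the height $Y$ have volume $O(\eps^{-1}Y^{-3/2})=O(\eps^{1/8})$.

Define the weight $\omega(\alpha)=\one_G(\alpha)\min_s\zeta(x(s))$. For every $s\in[t_0,t]$ we have
\begin{equation}\label{weight}
\int\big(\zeta(x(s))-\omega\big)\,d\alpha\le\int_{t_0}^t\!\int_\Omega|\nabla\zeta||u|+o(1)=\mathbf{err},
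\end{equation}
because $\int|\nabla\zeta|^2\rho\lesssim\vartheta^2$ by \eqref{apriori}.

For a function $0\le f\le\one_G$, let $\rho_f(\cdot,s)\le\rho(\cdot,s)$ be the density of the image of $f\,d\alpha$ under the map $\alpha\mapsto x(s)$. The functions $k*\rho_f$ have a common compact support. They are uniformly Lipschitz in $(x,s)$, since $\int_G|u|\,d\alpha$ is bounded. So \eqref{v1} applies, and gives
\begin{equation}\label{Jsum}
\int fJ\,d\alpha=\int_{t_0}^{t-\ell}\!\!\int p_b\,(k*\rho_f)\,dx\,ds=\int_{t_0}^{t-\ell}\!\!\int\rho\,(k*\rho_f)\,dx\,ds+o(1).
\end{equation}

\medskip
{\em 2. A lower bound for each particle.} By \eqref{euler} and \eqref{init},
\begin{equation}\label{Ilow}
I\ge\bP(x(t_0),t_0)+\int_{t_0}^t\tfrac12|u|^2\,ds-\phi(x(t),y(t),t)-o(1).
\end{equation}
For $\alpha\in G$ we bound the final value of $\phi$ by \eqref{ceil}. If the maximum there is $-\Lambda$, then $I\ge J-\ell-o(1)$. Otherwise we use Lemma~\ref{l:path} with $\gamma(s)=x(s)$, and the kinetic terms cancel. In both cases,
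\[
I-J\ge-C\ell-4\int_{t-\ell}^t|u|\,ds-o(1).
\]
Hence the negative part of $I-J$ satisfies
\begin{equation}\label{neg}
\int\omega^2(I-J)_-\,d\alpha=\mathbf{err}.
\end{equation}

\medskip
{\em 3. An upper bound for the sum.} We have $p+y\ge0$ and $\omega\le\zeta(x(s))$, and the good particles stay below $Y$. Thus \eqref{v2} gives
\[
\int\omega^2I\,d\alpha\le\int_{t_0}^t\!\int\zeta^2\big(2[\min(y,Y)]-2K\big)\,dx\,ds+o(1).
\]
For $J$ we use \eqref{Jsum} with $f=\omega^2$. Symmetrizing in $\alpha$ and $\alpha'$, we have at each time
\begin{align*}
\int\rho\,(k*\rho_{\omega^2})\,dx&=\iint k\big(x(s,\alpha)-x(s,\alpha')\big)\,\omega(\alpha)^2\,d\alpha\,d\alpha'\\
&\ge\int(j*\rho_\omega)^2\,dx\ \ge\ \int\big(2\zeta H\,(j*\rho_\omega)-\zeta^2H^2\big)\,dx\\
&=\int\zeta^2(2H\rho-H^2)\,dx+\mathbf{err}.
\end{align*}
The last step uses that $\zeta H$ is Lipschitz in $x$, together with \eqref{weight}. Subtracting, we arrive at
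\begin{equation}\label{slack}
\int\omega^2(I-J)\,d\alpha\le2\int_{t_0}^t\!\int\zeta^2(W-K)\,dx\,ds+\mathbf{err}.
\end{equation}
By \eqref{neg} it follows that $\iint\zeta^2K\le\iint\zeta^2W+\mathbf{err}$. Therefore
\[
2\int_{t_0}^t\!\int\zeta^2K\le\int_{t_0}^t\!\int\zeta^2(K+W)+\mathbf{err}\le\int_{t_0}^tE\,ds+\mathbf{err}.
\]
In view of \eqref{stage1}, this proves \eqref{equi}.

\medskip
{\em 4. The invading particles.} Let
\[
S=\{\alpha\in G:\ |x(0)|\ge1,\ |x(t)|<1-7t/2\},\qquad f=\omega^2\one_S,\qquad\mathcal M=\int f\,d\alpha .
\]
On the unit disc the flow $(\bU,\bH)$ is at rest, and $\bP(\cdot,0)$ equals a constant $\Phi_*$. For $|\bar x|\le1-\ell$ we apply Lemma~\ref{l:path} on $[t_0,0]$ to the constant path. By \eqref{v1} and \eqref{stage1}, the pressure integral there equals $h(|t_0|-\ell)+o(1)$. Using also Lemma~\ref{l:pos} and \eqref{Phi}, we get
\[
\phi_b(\bar x,t)\le\phi_b(\bar x,0)\le\Phi_*+C\ell+o(1).
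\]
If $\ell$ is small, then by \eqref{ceil} the same bound holds for the final value of $\phi$ on $S$.

Next, \eqref{Phi} implies $\frac d{ds}\bP(x(s),s)\le\frac12|u|^2-\bH$ for $s\le0$. So on $S$ the inequality \eqref{Ilow} gives
\[
I\ge\int_{t_0}^0\bH(x(s),s)\,ds+\bP(x(0),0)-\Phi_*+\int_0^t\tfrac12|u|^2\,ds-C\ell-o(1).
\]
Write $|x(0)|=1+\beta t$ with $\beta\ge0$. Since $|\bU(\cdot,0)|\le2$, we have
\[
\bP(x(0),0)-\Phi_*+\int_0^t\tfrac12|u|^2\,ds\ge t\Big(-2\beta+\tfrac12\big(\beta+\tfrac72\big)^2\Big)\ge6t .
\]

We compare this with \eqref{Jsum}. By \eqref{stage1}, the times $s\le0$ contribute
\[
\int f\int_{t_0}^0\bH(x(s),s)\,ds\,d\alpha+\mathbf{err}.
\]
For $s>0$ we use $H\le5$ to write
\[
\int\rho\,(k*\rho_f)\,dx\le5\mathcal M+\sqrt{2E}\,\|\rho_f\|_{L^2}.
\]
In the same way $\|\rho_f\|_{L^2}^2\le\int\rho\rho_f\le5\mathcal M+\sqrt{2E}\,\|\rho_f\|_{L^2}$, so $\|\rho_f\|_{L^2}\le C(\mathcal M+E)^{1/2}$. Altogether, with absolute constants,
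\[
\int f(I-J)\,d\alpha\ge t\mathcal M-C\int_0^t\big(E+\sqrt{E\mathcal M}\big)ds+\mathbf{err}\ge\frac{t\mathcal M}2-C\int_0^tE\,ds+\mathbf{err}.
\]
By \eqref{neg}, \eqref{slack} and \eqref{stage1}, the left hand side is at most $2\int_0^tE\,ds+\mathbf{err}$. Thus
\[
t\mathcal M\le C\int_0^tE\,ds+\mathbf{err}.
\]
Finally, the particles with $|x(0)|<1$ have volume $\pi h+o(1)$, by \eqref{stage1}. Hence, by \eqref{weight}, the integral on the left in \eqref{speed} is at most $\mathcal M+\pi h+\mathbf{err}$. This proves \eqref{speed}.
\end{proof}

\section{Proof of the main result}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $T>0$ be a small absolute constant, to be fixed below, and set
\[
\sigma=T^5,\qquad h=\sigma^2,\qquad t_1=2T .
\]
By rescaling space and time, it suffices to prove the theorem for this $h$ and for $g=1$. Given $\delta$, we take the flow $(\bU,\bH)$ of Proposition~\ref{p:sw}. We will show that there is no sequence of classical solutions as in Section~\ref{s:long}. Suppose that there is one. All constants in Steps 1 to 3 are absolute.

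\medskip
{\em 1. The reference flow.} We first continue the water outside the front past $t=0$. Let $(w^o,z^o)$ solve \eqref{riem} for $\tau=-t\le0$. As data we take those of $(\bU,\bH)$ at $t=0$, except that $w$ is replaced by $4$ for $r\le1+\sigma$. In order to solve on the whole line, we replace $1/r$ by a smooth bounded function for $r<1/4$. By Proposition~\ref{p:sw}(c), the $C^1$ norm of the data is bounded by an absolute constant. So for small $T$ the solution exists for $0\le t\le T$ and obeys a similar bound. The corresponding functions $q^o,c^o$ satisfy $(c^o)^2\le5$ and
\begin{equation}\label{edge}
|q^o-2|+|c^o-1|\lesssim t+\sigma+|r-1| .
\end{equation}

Next we attach to it a smoothed version of Ritter's solution \cite{Ri}, using the regularization of \cite{MN}. Let $\lambda_0$ be smooth, with $0\le\lambda_0'\le1$, equal to $-1$ on $(-\infty,-2]$ and to $2$ on $[2,\infty)$. Let $\lambda(\xi,t)$ solve
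\[
\lambda_t+\lambda\lambda_\xi=0,\qquad\lambda(\xi,0)=\lambda_0(\xi/\sigma).
\]
Then $0\le\lambda_\xi\le1/(t+\sigma)$, and $\lambda_\xi$ is supported in the fan $-t-2\sigma\le\xi\le2t+2\sigma$. Moreover, $t\lambda\le\xi+2\sigma$ for $\xi\ge0$. The functions
\[
\tilde U=\tfrac23(1+\lambda),\qquad\tilde H=\tfrac19(2-\lambda)^2
\]
solve \eqref{sw} in one dimension. With $\xi=1-2t-r$, we define for $0\le t\le T$
\[
U=-\big(1-\chi_0(4r)\big)\big(q^o+\tilde U(\xi,t)\big)e_r,\qquad H=(c^o)^2\,\tilde H(\xi,t).
\]

Outside the fan, on the side of large $r$, this is an exact solution of \eqref{sw}. On the side of small $r$ we have $H=0$, and $U$ is bounded in $C^1$. In the fan, the terms of size $\lambda_\xi$ in the residuals cancel up to the factors $q^o-2$ and $(c^o)^2-1$. These are $O(t+\sigma)$ by \eqref{edge}. Consequently $|U|\lesssim1$, $0\le H\le5$, and
\begin{equation}\label{res}
|R_1|+|R_2|\lesssim\one_{|x|<2},\qquad\nabla U=\tfrac23\lambda_\xi\,e_r\otimes e_r+O(1).
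\end{equation}

\medskip
{\em 2. The relative energy.} Let $e(t)=\limsup E(t)$, computed for this pair $(U,H)$. At $t=0$ the pair agrees with $(\bU,\bH)$ for $r\ge1+2\sigma$. For $r\le1-2\sigma$ we have $H=0$ and $\bH=h$. So by \eqref{stage1},
\[
e(0)=\frac12\int\big(\bH|\bU-U|^2+(\bH-H)^2\big)dx\lesssim\sigma .
\]
We apply Proposition~\ref{p:rel} with an absolute $M$ and with $\nu=\frac{2}{3(s+\sigma)}\one_{|x|<2}$. By \eqref{res}, the residual terms are $O(E+E^{1/2})$. The weight $1/(s+\sigma)$ is decreasing. So after an integration by parts in time, \eqref{equi} and Fatou's lemma give
\[
\limsup\int_0^t\frac1{s+\sigma}\Big(2\int_{|x|<2}K\,dx-E\Big)ds\le0 .
\]
We thus obtain
\[
e(t)\le C\sigma+\int_0^t\Big(\frac{2\,e(s)}{3(s+\sigma)}+Ce(s)+Ce(s)^{1/2}\Big)ds .
\]
For small $T$, Young's inequality turns this into
\[
e(t)\le C\sigma+C(t+\sigma)^2+\frac34\int_0^t\frac{e(s)}{s+\sigma}\,ds .
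\]
The function $e$ is bounded, so Gronwall's inequality yields
\begin{equation}\label{efinal}
e(t)\lesssim\sigma^{1/4}(t+\sigma)^{3/4}+(t+\sigma)^2\lesssim T^2,\qquad0\le t\le T .
\end{equation}

\medskip
{\em 3. The contradiction.} At time $T$ consider the annulus $\mathcal A=\{\frac32T<\xi<\frac74T\}$. It lies in the disc $|x|<1-7T/2$, and its area is comparable to $T$. On $\mathcal A$ we have $\lambda\le15/8$, so $H\gtrsim1$. By \eqref{efinal} and the Cauchy-Schwarz inequality, there is an absolute $c_1>0$ such that
\[
\liminf\int_{\mathcal A}\rho(x,T)\,dx\ge c_1T-CT^{3/2}.
\]
On the other hand, \eqref{speed} and \eqref{efinal} give
\[
\limsup\int_{\mathcal A}\rho(x,T)\,dx\le CT^2 .
\]
These two bounds are incompatible once $T$ is small enough. We fix such a $T$, and note that it does not depend on $\delta$.

\medskip
{\em 4. Return to the original variables.} We have shown that there is $\eps_0>0$ with the following property. If $\eps<\eps_0$ and the norm in \eqref{data} is less than $\eps_0$, then no classical solution exists on $[t_0,2T]$. Undoing the long wave scaling, the data at the center of this neighborhood are
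\[
\eta_0(x)=\bH(\eps x,t_0)-h,\qquad\psi_0(x)=\eps^{-1}\bP(\eps x,t_0),
\]
and we can take $T_*=\eps^{-1}(2T-t_0)$. These data are radial, smooth and compactly supported.

We have $\nabla\psi_0(x)=\bU(\eps x,t_0)$, and both $L^\infty$ and $\dot H^1$ are invariant under dilations of $\R^2$. Hence the norm of $(\eta_0,\nabla\psi_0)$ in these spaces is at most $\delta$, by Proposition~\ref{p:sw}(a). All the remaining terms in \eqref{small} are $O(\eps)$. Since $\delta$ is arbitrary, and $\eps$ can be taken as small as we like, the theorem follows.
\end{proof}

\end{document}
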